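\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\mao}{mao}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Equidistribution of large cycles of automorphisms\\ and affine maps of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(x_t)$ be a cycle of an automorphism, or of a bijective affine map, of a finite group $G$, and let $\pi$ be a unitary representation of $G$. We prove that the mean of $\pi(x_t)$ has norm at most $|G|^{-\epsilon}$, unless $\pi(x_t)w$ is constant on a residue class modulo some $k\leq|G|^{\delta}$ for some vector $w\neq0$. Here $\delta>0$ is arbitrary and $\epsilon>0$ depends on $\delta$ alone. This extends the exponential sum estimate of Bourgain, Glibichuk and Konyagin from groups of prime order to all finite groups. It follows from a theorem on two arbitrary elements $a,b$ of a finite group $\Gamma$: their fixed spaces in a unitary representation are orthogonal up to $|\Gamma|^{-\epsilon}$, unless $a^k$ and $b^k$ have a common nonzero fixed vector for some $k\leq|\Gamma|^{\delta}$. We also show that for some such $k$, the group $\langle a^k,b^k\rangle$ is a product of boundedly many copies of $\langle a^k\rangle$ and $\langle b^k\rangle$.
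\end{abstract}

\section{Introduction}

\subsection{Background, definitions and main results}

An automorphism of a nontrivial finite group $G$ has order less than $|G|$, by a theorem of Horo\v{s}evski\u{\i} \cite{Hor}. Bors \cite{Bor1} classified the automorphisms with a cycle through at least half of the group. In \cite{Bor2,Bor3,Bor4}, he restricted the structure of groups with an automorphism or an affine map $x\mapsto g_0\alpha(x)$ of large order or with a large cycle. One motive for this work is pseudorandom number generation, and \cite[Question 4.1.2]{Bor1} asks which affine maps of finite groups are suitable for that purpose. A long period is only the first requirement. One also needs the cycle to be well distributed in $G$, and this is the subject of the present paper.

For abelian $G$, distribution is governed by exponential sums. Bourgain, Glibichuk and Konyagin \cite{BGK} proved that a subgroup $H\leq\mathbb{F}_p^{\ast}$ of order greater than $p^{\delta}$ satisfies
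\begin{equation}\label{bgk}
\Big|\frac{1}{|H|}\sum_{x\in H}e^{2\pi i\xi x/p}\Big|\leq p^{-\epsilon}\qquad(\xi\in\mathbb{F}_p^{\ast}),
\end{equation}
where $\epsilon=\epsilon(\delta)>0$. Under suitable hypotheses, there are such estimates for $\mathbb{F}_p^d$ \cite{Bou1}, for $\Z/q\Z$ \cite{Bou2}, for finite fields \cite{BC}, for finite commutative rings \cite{Bou3} and for orbits of subgroups of $\mathrm{GL}_d(\mathbb{F}_p)$ with $d$ fixed \cite{Pel}; see \cite{OSV} for explicit bounds for matrix powers. On the nonabelian side, the method of Bourgain and Gamburd \cite{BG} yields equidistribution in particular families of linear groups, see for instance \cite{BGS,BV,Var}. We know of no earlier result of this kind that covers all finite groups.

\begin{definition}
Let $G$ be a finite group, $\alpha\in\Aut(G)$ and $g_0\in G$. A sequence $(x_t)_{t\in\Z}$ with $x_{t+1}=g_0\alpha(x_t)$ is called an \textbf{affine cycle} in $G$. Let $T$ be its period, $\pi$ a unitary representation of $G$, and $z\in\mathbb{C}$ with $z^T=1$.

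(1) We set $M(\pi,z):=\frac1T\sum_{t=0}^{T-1}z^t\pi(x_t)$.

(2) We denote by $\kappa(\pi,z)$ the least $k\geq1$ for which there is a vector $w\neq0$ such that $t\mapsto z^t\pi(x_t)w$ is constant on some residue class modulo $k$.
\end{definition}

The matrices $M(\pi,1)$ are the Fourier coefficients of the cycle, and a small value of $\kappa$ is an algebraic obstruction to pseudorandomness. Indeed, $k:=\kappa(\pi,z)$ divides $T$, and on expanding the indicator function of the residue class in characters, one finds that
\begin{equation}\label{converse}
\max_{\omega^k=1}\|M(\pi,\omega z)\|\geq\frac{1}{\kappa(\pi,z)}.
\end{equation}

\begin{question}\label{ques}
Is this the only obstruction?
\end{question}

On the scale of powers of $|G|$, the answer is yes, uniformly for all groups, maps and representations.

\begin{theorem}\label{cycleTheo}
For every $\delta>0$, there is $\epsilon>0$ such that for every affine cycle in a finite group $G$ and all $\pi$ and $z$ as above,
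\[\kappa(\pi,z)>|G|^{\delta}\quad\Longrightarrow\quad\|M(\pi,z)\|\leq|G|^{-\epsilon}.\]
\end{theorem}

\begin{corollary}\label{cycleCor}
For every $\delta>0$, there are $\epsilon>0$ and $m$ with the following property. Let $(x_t)$ be an affine cycle in a finite group $G$, and assume that no set $\{x_{u+kt}\mid t\in\Z\}$ with $1\leq k\leq|G|^{\delta}$ lies in a coset of a proper subgroup. Then $\|M(\pi,1)\|\leq|G|^{-\epsilon}$ for all nontrivial irreducible $\pi$, and every element of $G$ is a product of $m$ terms of the cycle.
\end{corollary}

\begin{example}
(1) For $G=\Z/p\Z$ and $x_t=\theta^t$, the value $\kappa(\pi,1)$ is the order of $\theta$ for each nontrivial character $\pi$. So Theorem \ref{cycleTheo} gives (\ref{bgk}).

(2) Let $(y_t)$ satisfy a linear recurrence of order $d$ over $\Z/q\Z$ with invertible companion matrix. Taking $G=(\Z/q\Z)^d$, we see that either the mean of $e^{2\pi iy_t/q}$ has absolute value at most $q^{-\epsilon d}$, or $(y_t)$ is constant on a residue class modulo some $k\leq q^{\delta d}$. Both $q$ and $d$ are unrestricted.

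(3) For any elements $g,h$ of any finite group, $x_t=g^th^{-t}$ is an affine cycle.
\end{example}

We derive Theorem \ref{cycleTheo} from a result on the angle between two fixed spaces. Such angles are familiar from criteria for Kazhdan's property (T), see \cite{EJ}. Given a unitary representation, we write $P_a$ for the orthogonal projection onto the vectors fixed by $a$.

\begin{theorem}\label{angleTheo}
For every $\delta>0$, there is $\epsilon>0$ with the following property. Let $a,b$ be elements of a finite group $\Gamma$, and assume that $\|P_aP_b\|>|\Gamma|^{-\epsilon}$ in some unitary representation of $\Gamma$. Then $a^k$ and $b^k$ have a common nonzero fixed vector in this representation for some $k$ with $1\leq k\leq|\Gamma|^{\delta}$.
\end{theorem}

The last main result determines when two cyclic subgroups mix a finite group in boundedly many steps. We denote the uniform probability measure on a subgroup $H$ by $\mu_H$.

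\begin{theorem}\label{mixTheo}
For every $C\geq1$, there are $\epsilon>0$ and $m$ with the following property. Let $L=\langle a,b\rangle$ be a finite group such that
\begin{equation}\label{poly}
|L:\langle a^j,b^j\rangle|\leq j^C\quad\text{for all }j\geq1.
\end{equation}

(1) In each nontrivial irreducible representation $\rho$ of $L$, we have $\|P_aP_b\|\leq|\rho(L)|^{-\epsilon}$.

(2) All values of $(\mu_{\langle a\rangle}\ast\mu_{\langle b\rangle})^{\ast m}$ on $L$ lie between $\frac{1}{2|L|}$ and $\frac{3}{2|L|}$.

\noindent Conversely, if (2) holds for some $m$, then $|L:\langle a^j,b^j\rangle|\leq j^{2m+1}$ for all $j\geq1$.
\end{theorem}

Condition (\ref{poly}) is a strengthening of polynomial index growth in the sense of \cite{BMP}. Any pair of elements satisfies it after passing to small powers. This gives an analogue, for two cyclic subgroups of an arbitrary finite group, of the fact that connected algebraic subgroups generate in boundedly many steps.

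\begin{corollary}\label{genCor}
For every $\delta>0$, there is $m$ such that for all elements $a,b$ of a finite group $\Gamma$, some $k$ with $1\leq k\leq|\Gamma|^{\delta}$ satisfies $\langle a^k,b^k\rangle=(\langle a^k\rangle\langle b^k\rangle)^m$.
\end{corollary}

The proofs use the classification of finite simple groups, and they do not give explicit values of $\epsilon$ or $m$.

\subsection{Outline of the paper}

Section \ref{sec2} develops the tools, Section \ref{sec3} deduces the main results, and Section \ref{sec4} contains concluding remarks. The central step is a product theorem (Proposition \ref{productProp}): under (\ref{poly}), an approximate subgroup $X$ that contains large parts of $\langle a\rangle$ and $\langle b\rangle$ is a large part of $L$. The ideas are as follows.

\begin{enumerate}
\item After replacing $a$ and $b$ by small powers, $L$ has a normal series of bounded length whose factors are abelian or products of simple groups of bounded rank (Subsection \ref{sub22}). Horo\v{s}evski\u{\i}'s theorem controls the size of these powers. We then descend along the series, so assume that $X$ is large modulo a normal subgroup $N$.

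\item If $N$ is central, boundedly many commutators of elements of $X$ cover a large subgroup of $L'$ (Subsections \ref{sub23} and \ref{sub24}).

\item If $X$ is not large in $L$, then a bounded power of $X$ contains an element of $N$ with many conjugates. Otherwise, a homomorphism test, applied for one prime at a time, shows that $N$ is almost central (Subsection \ref{sub25}).

\item If $N$ is a product of simple groups or of fields, an entropy argument then enlarges the quotient in which $X$ is large (Subsection \ref{sub26}). General abelian $N$ are treated by applying this case to the rings of endomorphisms of $N$ generated by $a$ and by $b$ (Subsection \ref{sub27}).

\item The flattening method of \cite{BG} turns the product theorem into a bound for representations of large degree. In an irreducible representation of small degree, small powers of $a$ and $b$ commute, and this produces the common fixed vector.
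\end{enumerate}

\subsection{Notation}

All groups under study are finite, and representations are unitary and of finite degree. Norms of matrices are operator norms, and $\|\cdot\|_2$ refers to counting measure. We write $[x,y]=xyx^{-1}y^{-1}$, and denote the center, the exponent and the maximum automorphism order of $G$ by $\zeta G$, $\Exp(G)$ and $\mao(G)$. \emph{Simple} means nonabelian simple, and a \emph{semisimple} group is a direct product of simple groups. For a subset $X$ of a group, $X^m$ is the set of products of $m$ elements of $X$. Shannon entropy is denoted by $\Ent$. Whenever a pair $(a,b)$ is given, we set
\[A_k:=\langle a^k\rangle,\quad B_k:=\langle b^k\rangle,\quad L_k:=\langle a^k,b^k\rangle,\]
and omit the index $k=1$. The derived subgroup of $L_k$ is $L_k'$.

For $r\geq5$, a group is \emph{$r$-restricted} if it has no section isomorphic to $\mathrm{Alt}(r)$. This property is closed under sections and extensions. The letter $c$ denotes a sufficiently large constant depending only on $r$.

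\section{Tools for the proofs}\label{sec2}

\subsection{Results from the literature}

We use the bound $\mao(G)\leq|G|$ from \cite{Hor} without further comment. We also need the following results.

\begin{enumerate}
\item[(F1)] By the classification, a family of simple groups is $r$-restricted for some $r$ if and only if all but finitely many members are of Lie type and bounded rank. The members are then linear groups of bounded degree. For each $\eta>0$, the simple groups $S$ with $2\mao(S)\geq|S|^{\eta}$ form such a family; this follows from \cite[Theorems 1.1 and 2.1]{GMPS}.

\item[(F2)] An $r$-restricted primitive permutation group of degree $t$ has order at most $t^c$ \cite{BCP}.

\item[(F3)] Let $S$ be simple and $r$-restricted. Then $|\Out(S)|\leq c\log|S|$. Nontrivial projective representations of $S$ have degree at least $|S|^{1/c}$ \cite{LS}, so proper subgroups have index at least $|S|^{1/c}$. Moreover, $|\chi(g)|\leq|S|^{-1/c}\chi(1)$ for all $g\neq1$ and all nontrivial irreducible characters $\chi$ \cite{Glu}.

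\item[(F4)] If $S$ is as in (F3) and $E\ni1$ is a symmetric generating set with $|E|\geq|S|^{\beta}$, where $\beta>0$, then $E^m=S$ for some $m=m(r,\beta)$ \cite{BGT,PS}.

\item[(F5)] A finite linear group $H$ of degree $d$ over any field has normal subgroups $H_3\leq H_2\leq H_1$ such that $|H:H_1|$ is bounded in terms of $d$, $H_1/H_2$ is semisimple, $H_2/H_3$ is abelian and $H_3$ is unipotent \cite{LP}.

\item[(F6)] If a map $s$ between finite groups satisfies $s(xy)=s(x)s(y)$ for all but a proportion $\eta\leq\frac1{100}$ of the pairs $(x,y)$, then it agrees with a homomorphism on all but a proportion at most $2\eta$ of its domain \cite{BCLR}.
\end{enumerate}

A \emph{$K$-approximate subgroup} is a symmetric set $X\ni1$ such that $X^2$ is covered by $K$ left translates of $X$. Let $K\geq2$.

\begin{enumerate}
\item[(F7)] If $W\ni1$ is symmetric and $|W^3|\leq K|W|$, then $W^3$ is a $K^{O(1)}$-approximate subgroup \cite{Tao1}.

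\item[(F8)] If $\nu$ is a symmetric probability measure with $\|\nu\ast\nu\|_2\geq\|\nu\|_2/K$, then there are a $K^{O(1)}$-approximate subgroup $X$ and an element $g$ with $|X|\leq K^{O(1)}\|\nu\|_2^{-2}$ and $\nu(Xg)\geq K^{-O(1)}$ \cite[Lemma 1.4.1]{Tao2}.
\end{enumerate}

\subsection{Exponents and the structure of $\langle a^k,b^k\rangle$}\label{sub22}

\begin{lemma}[Exponent Lemma]\label{expLem}
Let $G$ be $r$-restricted.

(1) If $G$ is a transitive permutation group of degree $t$, then $\Exp(G)\leq t^c$.

(2) If $G\leq\Aut(K)$, then $\Exp(G)\leq|K|^c$.

(3) If $G\leq\mathrm{GL}_d(\mathbb{C})$ is irreducible, then for some $k\leq d^c$, all $k$-th powers in $G$ commute.

(4) If $N\unlhd G$ is semisimple and $\eta>0$, then $\Exp(G/N\mathrm{C}_G(N))=O_{r,\eta}(|N|^{\eta})$.
\end{lemma}

\begin{proof}
For (1): $G$ embeds in an iterated wreath product of primitive groups that are sections of $G$ and whose degrees multiply to $t$. Its exponent divides the product of their orders. Apply (F2).

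For (2): Let $p^e>1$ be the $p$-part of $\Exp(G)$, and let $g$ have order $p^e$. As $g^{p^{e-1}}$ fixes at most half of $K$, the exponent $e(x)$ of the group induced on the orbit of $x$ is divisible by $p^e$ for at least half of all $x\in K$. Hence $\log\Exp(G)\leq2\,\E_x\log e(x)$, and (1) applies.

For (3): $G$ transitively permutes $t$ blocks of dimension $e=d/t$, the stabilizer of a block inducing a primitive linear group $P$ on it. Set $Z:=\zeta P$. Matrices that are scalar on every block commute, so by (1) it suffices to show $\Exp(P/Z)\leq e^c$.

Normal subgroups of $P$ act homogeneously, and the abelian ones are scalar. Thus the Fitting subgroup $F$ has center $Z$ and class at most $2$; otherwise the penultimate nontrivial term of its lower central series would be abelian and noncentral. It follows that $|F:Z|\leq e^2$. An irreducible constituent for the product of the components of $P$ is a tensor product of nontrivial representations of the components. By (F3), the generalized Fitting subgroup therefore satisfies $|F^{\ast}:Z|\leq e^c$. Now (2) bounds the exponent of the group induced by $P/Z$ on $F^{\ast}/Z$. The kernel of this action embeds in $\mathrm{Hom}(F^{\ast}/Z,Z)$, since $\mathrm{C}_P(F^{\ast})=Z$, and so has exponent at most $|F^{\ast}:Z|$.

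For (4): The group embeds in the product of its images in $\Out(S^t)$, where $S^t$ runs over the minimal normal subgroups of $G$ in $N$. By (1) and (F3), such an image has exponent at most $t^c\cdot c\log|S|$. This is at most $|S^t|^{\eta}$ unless $|S^t|$ is bounded in terms of $r$ and $\eta$. Take the least common multiple.
\end{proof}

Let $G^{\flat}$ be the smallest normal subgroup of $G'$ with semisimple quotient. The \emph{height} of $G$ is the number of applications of $\flat$ needed to reach the trivial group. The operation commutes with surjective homomorphisms, and $N^{\flat}\leq G^{\flat}$ for $N\unlhd G$. Hence the height is subadditive in extensions, and the height of a subdirect product is the maximum of the heights of the factors. By (F5), finite linear groups of bounded degree have bounded height.

\begin{lemma}[Power Lemma]\label{powerLem}
For every $\delta>0$, there is $r$ such that for all elements $a,b$ of a finite group $\Gamma$ and a suitable $k\leq|\Gamma|^{\delta}$, every subgroup of $L_k$ is $r$-restricted and has height at most $r$.
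\end{lemma}

\begin{proof}
Set $\eta:=\delta/5$. We build $k$ as a product of several factors. Let $1=F_0\leq F_1\leq\cdots$ be the generalized Fitting series of $\Gamma$, and choose $1\leq h\leq\lceil1/\eta\rceil$ with $|F_h:F_{h-1}|\leq|\Gamma|^{\eta}$. A factor of size at most $|\Gamma|^{2\eta}$ makes $a^k$ and $b^k$ centralize $F_h/F_{h-1}$, and so $L_k\leq F_h$. The group $F_h$ has a $\Gamma$-normal series with at most $2h$ factors, each nilpotent or semisimple. Let $H\leq L_k$, and for a $\Gamma$-normal section $W=M/N$, put $H_W:=(H\cap M)N/N$. It suffices to make $H_W$ restricted and of bounded height for each factor $W$ of this series.

Let $W$ be semisimple, and so a product of chief factors $S^t$ of $\Gamma$. By considering the cycles on the simple factors, we see that $\mao(S^t)\leq(2\mao(S))^t$. Thus a factor of size at most $|W|^{2\eta}$ makes $L_k$ centralize all $S^t$ with $2\mao(S)<|S|^{\eta}$. Then $H_W$ lies in the product of the other simple factors. By (F1), it is restricted and is a subdirect product of linear groups of bounded degree.

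Let $W$ be nilpotent, and let $P$ be its Sylow $p$-subgroup. By merging consecutive factors of a $\Gamma$-chief series, cut $P$ into at most $2/\eta+1$ sections, each of which is abelian or has order at most $|P|^{\eta}$. A single power of $p$ of size at most $|P|^{\eta}$ makes $a^k$ and $b^k$ act as $p'$-automorphisms on all sections $V$ of the second kind. For each such $V$, choose $0\leq i<\lceil1/\eta\rceil$ with $|V^{(i)}:V^{(i+1)}|\leq|V|^{\eta}$. A factor of size at most $|V|^{2\eta}$ makes $a^k$ and $b^k$ centralize $V^{(i)}/V^{(i+1)}$, and hence $V^{(i)}$, by coprimality. Then $H_V$ has derived length at most $i+1$. Doing this for all $p$ bounds the derived length of $H_W$ at the cost of a factor of size at most $|W|^{3\eta}$. In total, $k\leq|\Gamma|^{5\eta}$.
\end{proof}

\subsection{Robust pairs and products of commutators}\label{sub23}

\begin{definition}
(1) The pair $(a,b)$ is \textbf{$C$-robust} if $|L:L_j|\cdot|L':L_j'|\leq j^C$ for all $j\geq1$.

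(2) A probability measure on a group is \textbf{$\gamma$-spread} if each coset of each normal subgroup of index $h$ has measure at most $h^{\gamma-1}$.
\end{definition}

Both properties pass to quotients. A $\frac12$-spread measure on a cyclic group gives measure less than $\frac34$ to each proper subgroup.

\begin{lemma}\label{robustLem}
For every pair $(a,b)$ and every $C>0$, there is $k\leq|L|^{2/C}$ such that $(a^k,b^k)$ is $C$-robust.
\end{lemma}

\begin{proof}
Choose $k$ to minimize $|L_k||L_k'|k^C$, and compare with $1$ and with $kj$.
\end{proof}

\begin{lemma}[Commutator Lemma]\label{commLem}
For all $C\geq1$ and $r$, there are $\gamma\in(0,\frac12]$ and $m$ with the following property. Let $(a,b)$ be $C$-robust, let $L$ be $r$-restricted, let $Z\leq\zeta L$, and let $\nu$ be a $\gamma$-spread measure on $L/Z$. Then every element of $L'$ is a product of $m$ commutators $[x,y]$ with $xZ$ and $yZ$ in the support of $\nu$.
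\end{lemma}

\begin{proof}
Let $\rho$ be irreducible of degree $d\geq2$, with character $\chi$. By Lemma \ref{expLem}(3), $\rho(L_j)$ is abelian for some $j=j(\rho)$ with $2\leq j\leq d^c$. Hence $|\rho(L')|\leq j^C$. The two generators of $\rho(L)$ then have at most $j^C$ conjugates each, so $\rho(L)$ has order at most $j^{2C}$ modulo scalars. For $\gamma:=1/(8Cc)$, the image of $\nu$ in this quotient is at most $d^{1/4}$ times the uniform measure.

Let $x,y,x'$ be independent with law $\nu$, and put $T_{\rho}:=\E\,\rho([x,y])$. For unit vectors $v,w$,
\[v^{\ast}T_{\rho}w=\sum_{e,f,g}\E\big[(v^{\ast}\rho(x))_e\,\rho(x^{-1})_{fg}\big]\cdot\E\big[\rho(y)_{ef}\,(\rho(y^{-1})w)_g\big].\]
The sum of the squared absolute values of the first factors is at most
\[\E\,|v^{\ast}\rho(xx'^{-1})v|\,|\chi(xx'^{-1})|\leq\frac{d^{1/4}}{|L|}\sum_{h\in L}|v^{\ast}\rho(h)v|\,|\chi(h)|\leq d^{-1/4},\]
by the Cauchy--Schwarz inequality and Schur orthogonality. The same bound holds for the second factors. Therefore $\|T_{\rho}\|\leq d^{-1/4}\leq j^{-1/(4c)}$.

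The $\rho$ with a given value of $j(\rho)$ are trivial on $L_j'$, so the squares of their degrees sum to at most $|L:L_j'|\leq|L:L'|j^C$. By Fourier inversion, a product of $m$ independent commutators equals a given $h\in L'$ with probability
\[\frac1{|L|}\sum_{\rho}\deg(\rho)\tr(T_{\rho}^m\rho(h^{-1}))\geq\frac1{|L'|}\Big(1-\sum_{j\geq2}j^{C-m/(4c)}\Big).\]
This is positive for large $m$.
\end{proof}

\subsection{Approximate subgroups and central factors}\label{sub24}

From here to the end of Section \ref{sec2}, we use coarse dimension, as in \cite{Hru}. Objects depend on a suppressed index $\iota\in\mathbb{N}$ unless they are called \emph{fixed}. Limits and $o$-notation refer to a nonprincipal ultrafilter, and assertions are meant for almost all $\iota$. There is a parameter $n\to\infty$, and all groups have order $e^{O(n)}$. We put $\dim Y:=\lim\frac1n\log|Y|$, and call a positive integer \emph{small} if it is $e^{o(n)}$. If a quantity is small for every choice of a sequence of elements, then its maximum over the elements is small.

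We will use the following \emph{diagonal argument}. Suppose that for each fixed $q$, some object satisfies given inequalities with error $1/q$. Taking at each $\iota$ the largest possible $q\leq\iota$, we get an object that satisfies them with error $o(1)$.

An \emph{approximate subgroup} is a $K$-approximate subgroup $X$ with $K$ small. For a subgroup $H$ and $m\geq2$, the set $X^m\cap H$ is covered by $K^{m-1}$ translates of $X^2\cap H$. So for fixed $m$, it is an approximate subgroup, and
\begin{equation}\label{dimEq}
\dim(X^m\cap H)=\dim X+\dim H-\dim XH,
\end{equation}
because $|X|\leq|XH/H|\cdot|X^m\cap H|\leq|X^{m+1}|$. We say that $X$ \emph{fills} $H$ if $\dim(X^2\cap H)=\dim H$, or equivalently, if $\dim XH=\dim X$. For $X\subseteq L$ and $N\unlhd L$, we say that $X$ \emph{fills $L/N$} if $\dim XN=\dim L$. The following facts are immediate from (\ref{dimEq}) and counting.

\begin{enumerate}
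\item[(A1)] If $X$ fills $H$, it fills all subgroups of $H$ and all groups containing $H$ with small index. If it fills $H_1$ and $H_2$, and $H_1H_2$ is a subgroup, it fills $H_1H_2$. If it fills $N$ and $L/N$, it fills $L$.

\item[(A2)] Let $X$ fill $L/N$, and let $L_{\ast}\leq L$ and $N_{\ast}\leq N$ have small index, with $N_{\ast}\unlhd L_{\ast}$. Then $X^4\cap L_{\ast}$ fills $L_{\ast}/N_{\ast}$.
\end{enumerate}

\begin{definition}
A \textbf{configuration} is a triple $(a,b,X)$ such that, for some fixed $C\geq1$ and $r$, the pair $(a,b)$ is $C$-robust, $L$ is $r$-restricted, and $X\subseteq L$ is an approximate subgroup that fills $A$ and $B$.
\end{definition}

Quotients of configurations are configurations. By (A1), $X$ always fills $L/L'$.

\begin{lemma}[Spreading Lemma]\label{spreadLem}
Let $(a,b,X)$ be a configuration in which $X$ fills $L/N$, let $k_0$ be small, and fix $\gamma>0$. Then there is a small multiple $k$ of $k_0$ such that $(a^k,b^k)$ is $2C$-robust and there are $\gamma$-spread measures $\nu_A$, $\nu_B$ and $\nu$ on $A_k$, $B_k$ and $L_kN/N$, supported on $X^4$, $X^4$ and $X^4N/N$ respectively.
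\end{lemma}

\begin{proof}
For $i=1,2,3$, let $G_i(k)$ be $A_k$, $B_k$, $L_kN/N$, and let $E_i$ be $X^2\cap A$, $X^2\cap B$, $XN/N$. Let $f_i(k)$ be the logarithm of the largest density of $E_i$ in a left coset of $G_i(k)$. Then $-o(n)\leq f_i(1)\leq f_i(k)\leq f_i(kj)\leq0$. Among the multiples of $k_0$, let $k$ minimize
\[\Psi(k):=\log(|L_k||L_k'|)+2C\log k-\frac{2C}{\gamma}\sum_if_i(k).\]
By robustness, $\log(|L||L'|)+C\log k\leq\Psi(k)\leq\Psi(k_0)\leq\log(|L||L'|)+o(n)$, so $k$ is small. The inequality $\Psi(k)\leq\Psi(kj)$ reads
\[\log(|L_k:L_{kj}||L_k':L_{kj}'|)+\frac{2C}{\gamma}\sum_i(f_i(kj)-f_i(k))\leq2C\log j.\]
All terms are nonnegative. So $(a^k,b^k)$ is $2C$-robust, and $f_i(kj)-f_i(k)\leq\gamma\log j$. Choose a coset $gG_i(k)$ of largest density, with $g\in E_i$, and take the uniform measure on $g^{-1}E_i\cap G_i(k)$. It is $\gamma$-spread, since a normal subgroup of index $j$ in $G_i(k)$ contains $G_i(kj)$.
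\end{proof}

By \emph{passing to $L_k$}, we mean replacing $(a,b,X)$ by the configuration $(a^k,b^k,X^4\cap L_k)$, with $k$ as in this lemma (where $N=L$ is allowed). Then $L_k$ and $L_k'$ have small index in $L$ and $L'$. In particular, if $X^4\cap L_k$ fills $L_k$, then $X$ fills $L$.

\begin{lemma}\label{centralLem}
Let $(a,b,X)$ be a configuration in which $X$ fills $L/\zeta L$. Then $L_k'\subseteq X^m$ for some small $k$ and fixed $m$, and $X$ fills $L$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{spreadLem} with $N=\zeta L$, and then Lemma \ref{commLem} to $L_k$ with $Z=L_k\cap\zeta L$. Central factors do not change commutators, so $L_k'\subseteq X^m$. By (A1), $X$ fills $L_k=L_k'A_kB_k$ and hence $L$.
\end{proof}

\subsection{Finding elements in a normal subgroup}\label{sub25}

The next lemma prevents $X$ from behaving like a complement to $N$. Approximate homomorphisms serve a related purpose in \cite{Var}.

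\begin{lemma}[Lifting Lemma]\label{liftLem}
Let $(a,b,X)$ be a configuration, and let $N\leq L'$ be normal in $L$. Assume that $X$ fills $L/N$ but not $L$. Then for some fixed $m$, there is $v\in X^m\cap N$ whose orbit under conjugation by $A$ or by $B$ has positive dimension.
\end{lemma}

\begin{proof}
Assume not. If $j$ is the product of the two orbit lengths of $v$, then $L_j$ centralizes $v$. So for each fixed $m$, all elements of $X^m\cap N$ have a small number of conjugates in $L$.

Take $k$, $\nu_A$, $\nu_B$ and $\nu$ from Lemma \ref{spreadLem}, with $\gamma$ given by Lemma \ref{commLem} for $2C$ and $r$, and put $Q:=L_kN/N$. Then for some fixed $m$, every coset $x\in Q'$ has a representative $s(x)\in X^m$. Choose independently $x,y\in Q'$ uniformly, $g$ according to $\nu_A$ and $h$ according to $\nu_B$, and set
\begin{align*}
v_1&:=s(x)s(y)s(xy)^{-1},& v_2&:=gs(x)g^{-1}s(gxg^{-1})^{-1},\\
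v_3&:=hs(x)h^{-1}s(hxh^{-1})^{-1},& v_4&:=[g,h]s(x)s([g,h]x)^{-1}.
\end{align*}
These elements lie in $N$ and in a fixed power of $X$. Let $e$ be the product of the exponents of the permutation groups that $L$ induces on their four conjugacy classes. By Lemma \ref{expLem}(1), $\E\log e=o(n)$.

Put $\eta:=10^{-3}$. For a prime $p$, let $e_p$ be the $p$-adic valuation of $e$, and define
\[q:=\prod_pp^{\lfloor\E e_p/\eta\rfloor}.\]
Then $q$ is small. By Markov's inequality, for each $p$, the number $p^{e_p}$ divides $q$ with probability at least $1-\eta$. Let $K_p\unlhd L$ be the centralizer in $N$ of the $q$-th powers of all $p$-elements of $L$. It follows that $v_1,\ldots,v_4\in K_p$ with probability at least $1-\eta$.

We claim that $L_k'\cap N\leq K_p$, and work modulo $K_p$ to prove this. By (F6), $s$ differs from a homomorphism $\sigma$ on a proportion at most $2\eta$ of $Q'$. Homomorphisms that agree on more than half of a group are equal. Hence $\sigma(x)\in x$ for all $x$, and $H:=\sigma(Q')$ meets $N$ trivially. With probability at least $1-5\eta$, we have $g\sigma(x)g^{-1}=\sigma(gxg^{-1})$. So for a set of $g$ of measure at least $1-10\eta$, this holds for more than half of all $x$, and then for all $x$. These $g$ generate $A_k$, which therefore normalizes $H$. The same goes for $B_k$. Finally, $[g,h]\in H$ with probability at least $1-5\eta$. For a set of $g$ of measure at least $1-50\eta$, this holds for a set of $h$ of measure at least $\frac9{10}$, so that $g$ centralizes $B_k$ modulo $H$. These $g$ again generate $A_k$. Thus $L_k'\leq H$, which proves the claim.

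As the claim holds for all $p$, the group $L_q$ centralizes $L_k'\cap N$. Pass to $L_l$ for a small multiple $l$ of $kq$. Then $L_l'\cap N$ is central in $L_l$, and it has small index in $N$ since $N\leq L'$. By (A2) and Lemma \ref{centralLem}, $X$ fills $L$, a contradiction.
\end{proof}

\subsection{Completely reducible factors}\label{sub26}

The following proof uses the regularization of subsets of direct products from \cite{BGS,Var}, the entropic triangle and fibring inequalities (see \cite{GGMT}), and the quotient sets of \cite{BKT}. We include the arguments in the form that we need.

\begin{lemma}\label{crLem}
Let $(a,b,X)$ be a configuration, and let $N\leq L'$ be a normal subgroup of $L$ such that $X$ fills $L/N$. Then $X$ fills $L$ in each of the following cases.

(I) $N$ is semisimple.

(II) $N$ is a product of abelian minimal normal subgroups of $L$, and $L/\mathrm{C}_L(N)$ is abelian.
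\end{lemma}

\begin{proof}
\emph{Step 1: Reductions.} We first pass to a suitable $L_k$. In case (II), we replace $N$ by $N\cap L_k'$, which is completely reducible under $L_k$ by Clifford's theorem. In case (I), Lemma \ref{expLem}(4) lets us assume that $L_k\leq N\mathrm{C}_L(N)$. By (F3), the simple factors of $N$ onto which $N\cap L_k$ does not project have a product of small order. Let $N_{\ast}$ be the intersection of $L_k$ with the product of the other factors. It has small index in $N$, and its projection to each factor is normal, hence trivial or onto. So $N_{\ast}$ is a direct product of simple diagonal subgroups with disjoint supports, on each of which $L_k$ induces inner automorphisms. We replace $N$ by $N_{\ast}$. In both cases, (A2) preserves the hypothesis.

Thus we may assume that there are $\frac12$-spread measures $\nu_A$ and $\nu_B$ on $A$ and $B$, supported on $X$, and that $N=\prod_iS_i$ is a direct product of minimal normal subgroups of $L$. In case (I), $S_i$ is simple and $L$ acts on it by inner automorphisms. In case (II), $S_i$ is the additive group of a field, and $a$ and $b$ act as multiplications by elements that together generate this field. Normal subgroups of $L$ inside $N$ have the same form. By the diagonal argument, we may assume that $N$ has least dimension among those modulo which $X$ fills $L$.

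Suppose that $X$ does not fill $L$. We will find a normal subgroup $N_0\leq N$ of smaller dimension such that $X$ fills $L/N_0$. By Lemma \ref{liftLem}, some $v\in X^m\cap N$ has an orbit of positive dimension under $A$, say. Factor out all $S_i$ for which $|S_i|\leq\sqrt n$ or on which $a$ has order less than $|S_i|^{\beta}$. The order of $a$ on their product is at most $\lfloor\sqrt n\rfloor!\,|N|^{\beta}$. So if the fixed number $\beta>0$ is small enough, the orbit of $v$ still has positive dimension in the quotient. It suffices to find $N_0$ there. Since $X$ fills $A$, we have $\dim(X^2\cap N)>0$.

\emph{Step 2: A length function.} There are a subset $Y\subseteq X^2\cap N$ of the same dimension and integers $d_i$ such that each prefix $z=(y_1,\ldots,y_{i-1})$ of an element of $Y$ has exactly $d_i$ continuations $y_i$. To obtain it, treat the coordinates from the last to the first. At each, keep the dyadic range of fibre sizes that carries the most elements, and trim these fibres to equal size. This loses a factor of at most $\prod_i(2+2\log_2|S_i|)=e^{o(n)}$.

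A \emph{sample} at level $i$ is the pair $(z,U)$ formed by the prefix and the $i$-th coordinate of a uniformly random element of $Y$. Write $U_z$ for $U$ conditioned on $z$, so that $\Ent(U_z)=\log d_i$. For a random variable $w$ with values in $S_i\rtimes\Aut(S_i)$, define
\[\ell_i(w):=\Ent(UwU'^{-1}\mid z,z')-\log d_i,\]
where $(z,U)$ and $(z',U')$ are samples independent of each other and of $w$. Then
\begin{equation}\label{lenEq}
\ell_i(w)=\ell_i(w^{-1})\geq0,\qquad\Ent(w)\leq\log d_i+\ell_i(w),\qquad\ell_i(ww')\leq\ell_i(w)+\ell_i(w'),
\end{equation}
even if $w$ and $w'$ are dependent. Only the last inequality needs proof. Take a third independent sample $(z'',U'')$ and condition on the three prefixes. Each of the pairs $(UwU''^{-1},U''w'U'^{-1})$ and $(Uw,w'U'^{-1})$ determines $Uww'U'^{-1}$, and together they determine $U''$, which is independent of the second pair. Submodularity of entropy gives
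\[\Ent(Uww'U'^{-1})+\Ent(U'')\leq\Ent(UwU''^{-1})+\Ent(U''w'U'^{-1}),\]
as required.

Put $\tau_i:=\E_z\ell_i(U_z)$. For $\varphi\in\Aut(S_i)$, we have $\ell_i(\varphi)=\Ent(U\varphi(U')^{-1}\mid z,z')-\log d_i$. In particular, an element of $S_i$ has the same length as the inner automorphism it induces. Multiplying by an independent variable does not decrease entropy, so with (\ref{lenEq}) we get
\begin{equation}\label{autEq}
\ell_i(\varphi)\leq\E_z\ell_i(\varphi(U_z))\leq2\ell_i(\varphi)+\tau_i.
\end{equation}

For $x\in L$, let $\varphi_i(x)$ be the automorphism that $x$ induces on $S_i$. Let $y,y',y''$ be independent and uniform on $Y$. Apply the chain rule along the coordinates, and condition each term further on the prefixes of $y,y',y''$. Since $|Y|=\prod_id_i$, this gives, for $x\in X$,
\[\sum_i\ell_i(\varphi_i(x))\leq\Ent(yxy'^{-1}x^{-1})-\log|Y|,\qquad\sum_i\tau_i\leq\Ent(yy''y'^{-1})-\log|Y|.\]
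Both right-hand sides are at most $\log|X^6\cap N|-\log|Y|=o(n)$. By Markov's inequality, there is $\eta=o(1)$ such that, apart from some $S_i$ whose product has small order,
\[\tau_i+\E_{x\sim\nu_A}\ell_i(\varphi_i(x))+\E_{x\sim\nu_B}\ell_i(\varphi_i(x))\leq\eta\log|S_i|.\]
Call such indices $i$ \emph{good}. We drop the index in the next two steps, whose implied constants are fixed and independent of $i$.

\emph{Step 3: At a good index, all inner automorphisms in case (I), and all nonzero scalars in case (II), have length $O(\eta\log|S|)$.} The $x\in L$ with $\ell(\varphi(x))\leq10\eta\log|S|$ have measure at least $\frac9{10}$ under both $\nu_A$ and $\nu_B$, so they generate $L$. They form a symmetric set, which contains $1$ by (\ref{autEq}). Let $E$ be the set of automorphisms that they induce. As $\nu_A$ is $\frac12$-spread, $|E|\geq\frac9{10}|S|^{\beta/2}$. Case (I) now follows from (F4) and (\ref{lenEq}).

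In case (II), assign length $0$ to the scalar $0$. By (\ref{lenEq}) and (\ref{autEq}), scalars satisfy $\ell(\xi\pm\xi')\leq2\ell(\xi)+2\ell(\xi')+2\tau$. So it suffices to obtain each scalar from $E$ by boundedly many field operations. Adjoin $0$ to $E$, and let $Q\supseteq E$ be the set of quotients $(e_1-e_2)/(e_3-e_4)$ with $e_j\in E$ and $e_3\neq e_4$. If $Q$ is not the whole field, it is not a subring, because $E$ generates the field. Then some $\xi\in(Q+Q)\cup QQ$ lies outside $Q$, whence $|E+\xi E|=|E|^2$. Replace $E$ by $E+\xi E$ and repeat. This can happen only boundedly often.

\emph{Step 4: Fix $\beta'>0$. At a good index with $d\geq|S|^{\beta'}$, we have $\log d\geq(1-o(1))\log|S|$.} Take independent samples $(z_j,U_j)$ for $j=1,\ldots,q$. In case (I), put $w:=g_1U_1\cdots g_qU_q$, with independent uniform $g_j\in S$. In case (II), put $w:=\sum_jg_jU_j$, with independent uniform nonzero scalars $g_j$. Form $w'$ from the same $g_j$ and $z_j$ and from conditionally independent copies $U_j'$ of the $U_j$. Put $u_j:=U_jU_j'^{-1}$, or $u_j:=U_j-U_j'$ in case (II); it is trivial with probability $1/d$.

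In case (I), repeated use of the identity $\E_g\chi(g^{-1}xgu)=\chi(x)\chi(u)/\chi(1)$ and (F3) give
\[\mathbb{P}(w=w')=\frac1{|S|}\sum_{\chi}\chi(1)^2\prod_{j=1}^q\frac{\E\chi(u_j)}{\chi(1)}\leq\frac1{|S|}+\Big(\frac1d+|S|^{-1/c}\Big)^q.\]
In case (II), additive characters give the same bound with $1/(|S|-1)$ in place of $|S|^{-1/c}$. For a suitable fixed $q$, the bound is at most $2/|S|$. By Jensen's inequality, the entropy of $w$ given all $g_j$ and $z_j$ is at least $\log(|S|/2)$. By (\ref{lenEq}), (\ref{autEq}) and Step 3, it is at most $\log d+O(\eta\log|S|)$. Since $|S|>\sqrt n$, the assertion follows.

\emph{Step 5: Conclusion.} Choose $\beta'$ with $\beta'\dim N<\dim Y$, and let $I$ be the set of good $i$ with $d_i\geq|S_i|^{\beta'}$. Then $\prod_{i\in I}S_i$ has positive dimension. By the chain rule, the projection of $Y$ to this product has at least $\prod_{i\in I}d_i$ elements, so it has full dimension by Step 4. Hence $X$ fills $L/N_0$ for $N_0:=\prod_{i\notin I}S_i$. This contradicts the minimality of $\dim N$.
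\end{proof}

\subsection{Abelian factors}\label{sub27}

Abelian groups are written additively in this subsection. For an automorphism $\theta$ of an abelian group $N$, we put $I_k(\theta):=(\theta^k-1)\Z[\theta^k]\subseteq\mathrm{End}(N)$. Note that $I_{kj}(\theta)\subseteq I_k(\theta)$.

\begin{lemma}[Ring Lemma]\label{ringLem}
Let $D\subseteq\langle\theta\rangle$ be symmetric, with $1\in D$ and $\dim D=\dim\langle\theta\rangle$. Let $u\to\infty$, and let $\mathcal{R}$ be the set of sums of at most $2u$ terms $\pm\varphi$ with $\varphi\in D^u$. Then there is a small $k$ such that
\[\dim(\mathcal{R}\cap I_k(\theta))=\dim I_k(\theta)\qquad\text{and}\qquad(\theta^k-1)I_k(\theta)\subseteq\mathcal{R}.\]
\end{lemma}

\begin{proof}
The ring $R:=\Z[\theta]$ has order at most $|N|$ (cf.~\cite{Wad}). To see this, assume that $N$ is a $p$-group, and let $p^iN/p^{i+1}N$ have order $p^{e}$. By the Cayley--Hamilton theorem, $\theta$ satisfies a monic integer polynomial of degree $e$ on $p^iN$. So $p^iR$ has $e$ additive generators, and $|p^iR:p^{i+1}R|\leq p^{e}$.

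Consider the permutations $a(x):=\theta x$ and $b(x):=\theta x+1-\theta$ of $R$, and identify translations with elements of $R$. Then $L_k\cap R=I_k(\theta)$ and $L_k'=(\theta^k-1)I_k(\theta)$. Put $W:=\{a^s,b^s\mid\theta^s\in D\}$, so that $W^u\cap R\subseteq\mathcal{R}$. By the pigeonhole principle, there is a power $w$ of $3$ with $3w\leq\sqrt u$ and $|W^{3w}|\leq e^{o(n)}|W^w|$. By (F7), $X:=W^{3w}$ is an approximate subgroup. It fills $A$ and $B$, and each fixed power of it lies in $W^u$.

Fix $\eta\in(0,1)$, and write $R$ as a product of local rings $R_i$, with residue fields $F_i$ and lengths $t_i$. If $t_i\leq1/\eta$, then $R_i$ has a series of at most $1/\eta$ irreducible $\langle\theta\rangle$-modules. Otherwise, cut a composition series of $R_i$ into at most $2/\eta+1$ sections of order at most $|R_i|^{\eta}$. The order of $\theta^{|F_i|-1}$ on $R_i$ is a prime power, so some power of $\theta$ with exponent at most $|R_i|^{2\eta}$ centralizes all these sections. Combine these series over $i$, first for the rings of one kind and then for those of the other, and apply Lemma \ref{robustLem} with $C=2/\eta$. We get $k\leq|R|^{4\eta}$ such that $(a^k,b^k,X^4\cap L_k)$ is a configuration and $L_k'$ has an $L_k$-normal series of fixed length, each factor of which is central or, by Clifford's theorem, as in Lemma \ref{crLem}(II).

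Descending along this series with Lemmas \ref{centralLem} and \ref{crLem}, we find that $X$ fills $L_k$. By Lemma \ref{centralLem}, after multiplying $k$ by a small number, $L_k'$ lies in a fixed power of $X$. Thus both assertions hold for some $k\leq|N|^{4\eta}e^{o(n)}$. The diagonal argument, with $\eta\to0$, gives a small $k$.
\end{proof}

\begin{lemma}\label{abLem}
Let $(a,b,X)$ be a configuration, and let $N\leq L'$ be an abelian normal subgroup of $L$ such that $X$ fills $L/N$. Then $X$ fills $L$.
\end{lemma}

\begin{proof}
Let $u\to\infty$ so slowly that $K^{u^3}=e^{o(n)}$, where $X$ is a $K$-approximate subgroup. Then $\dim(X^{u^3}\cap H)=\dim(X^2\cap H)$ for every subgroup $H$. Apply Lemma \ref{ringLem} to the automorphism $\theta$ of $N$ induced by $a$, with $D$ the image of $X^2\cap A$. This gives a set $\mathcal{R}$ and a small $k_0$. For fixed $m$ and $v\in X^m\cap N$, we have $\mathcal{R}v\subseteq X^{u^3}$. Consequently,
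\begin{equation}\label{fillEq}
X\text{ fills }I_k(\theta)v\quad\text{whenever }v\in X^m\cap N\text{ and }k_0\mid k.
\end{equation}
Everything said about $a$ applies to $b$ as well.

By the diagonal argument, there is a subgroup $H\leq N$ of largest dimension among those filled by $X$. Call $\xi\in\mathrm{End}(N)$ \emph{admissible} if $X$ fills $\xi H$. By (A1) and maximality, this is equivalent to $\dim(H+\xi H)=\dim H$. So sums and products of two admissible endomorphisms are admissible, as are arbitrary integer multiples of one. Elements of $\mathcal{R}$ and conjugations by elements of a fixed power of $X$ are admissible, since they map $X^2\cap H$ into $X^{u^3}$.

The set $X^2\cap A_{k_0}$ contains a generator of a subgroup of small index in $A$. Indeed, in a cyclic group of order $T$, at most $T^{1+o(1)}/J$ elements generate a subgroup of index at least $J$, by the divisor bound. Let $\theta_1$ be the automorphism induced by such a generator. For every $s\geq0$,
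\[\theta_1^s\in1+s(\theta_1-1)+(\theta^{k_0}-1)I_{k_0}(\theta),\]
so $\theta_1^s$ is admissible. Moreover, Lemma \ref{centralLem}, applied to $L/N$, gives $L_l'\subseteq X^mN$ for some small $l$ and fixed $m$. Hence Lemma \ref{spreadLem} provides a small $k$, divisible by $k_0$ and its analogue for $b$, such that $(a^k,b^k)$ is $2C$-robust and all elements of $L_k=L_k'A_kB_k$ act admissibly.

We now replace $H$ by an invariant subgroup, through a linear form of Schlichting's theorem \cite{Sch}. For $V\leq N$, put
\[f(V):=\E_{g\in L_k}\log|(V+gH):(V\cap gH)|=2\,\E_{g\in L_k}\log|V+gH|-\log|V|-\log|H|.\]
This function is $L_k$-invariant, and $f(V_1+V_2)+f(V_1\cap V_2)\leq f(V_1)+f(V_2)$. So the sum $V$ of all minimizers of $f$ is an $L_k$-invariant minimizer. Since $f(V)\leq f(H)=o(n)$, the group $V$ is filled by $X$ and has the same dimension as $H$. So does $V_{\ast}:=V\cap L_k'$.

If $X^4\cap L_k$ fills $L_k/V_{\ast}$, we are done. Otherwise, by (A2), Lemma \ref{liftLem} applies to the normal subgroup $(N\cap L_k')/V_{\ast}$ of $L_k/V_{\ast}$. It gives $v\in X^m\cap N$ whose orbit under $A_k$, say, has positive dimension modulo $V_{\ast}$. This orbit lies in $v+I_k(\theta)v$. By (\ref{fillEq}), $X$ fills $V_{\ast}+I_k(\theta)v$, which has larger dimension than $H$, a contradiction.
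\end{proof}

\subsection{A product theorem and flattening}

\begin{proposition}\label{productProp}
Let $L=\langle a,b\rangle$ satisfy (\ref{poly}) with fixed $C$. Then every approximate subgroup $X$ of $L$ that fills $A$ and $B$ fills $L$.
\end{proposition}

\begin{proof}
Fix $\delta\in(0,1)$. By Lemmas \ref{powerLem} and \ref{robustLem}, there is $k\leq|L|^{2\delta}$ such that $(a^k,b^k,X^4\cap L_k)$ is a configuration and $L_k$ has bounded height. Thus $L_k'$ has a characteristic series of fixed length with abelian or semisimple factors. Starting from $L_k/L_k'$ and descending with Lemmas \ref{crLem}(I) and \ref{abLem}, we see that $X$ fills $L_k$. By (\ref{poly}), $\dim X\geq(1-2C\delta)\dim L$. As $\delta$ was arbitrary, $\dim X=\dim L$.
\end{proof}

We now return to a statement about individual groups.

\begin{proposition}\label{flatProp}
For all $C\geq1$ and $\eta>0$, there is $m$ such that whenever $L=\langle a,b\rangle$ satisfies (\ref{poly}), the measure $\mu:=\mu_B\ast\mu_A\ast\mu_B$ satisfies $\|\mu^{\ast m}\|_2^2\leq|L|^{\eta-1}$.
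\end{proposition}

\begin{proof}
Otherwise, choose for each $\iota$ a counterexample with $m=2^{\iota}$. On any one group, $\mu^{\ast m}$ converges to the uniform measure, so $n:=\log|L|\to\infty$. The norms $\|\mu^{\ast2^i}\|_2$ are nonincreasing in $i$ and lie between $|L|^{-1/2}$ and $1$. Hence $\nu:=\mu^{\ast2^i}$ satisfies $\|\nu\ast\nu\|_2\geq e^{-o(n)}\|\nu\|_2$ for some $i<\iota$. By (F8), there are an approximate subgroup $X$ with $\dim X\leq1-\eta$ and an element $g$ with $\nu(Xg)\geq e^{-o(n)}$.

Write $\nu=\nu'\ast\mu_B$, where the probability measure $\nu'$ is right $A$-invariant, and put $f:=1_X\ast\nu$ and $f':=1_X\ast\nu'$. Both functions have values in $[0,1]$ and sum $|X|$. The sum of $f$ over $X^2g$ is at least $|X|\nu(Xg)$. Since $f=f'\ast\mu_B$, we get $\langle f',f\rangle=\|f\|_2^2\geq|X|/J$ for some small $J$. The points where $f$ or $f'$ is less than $1/(4J)$ contribute at most $|X|/(2J)$ to this inner product. So there is $y$ with $f(y),f'(y)\geq1/(4J)$.

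It follows that $1_{X^2}\ast\nu'\geq1/(4J)$ on $XyA$, whence $|XyA|\leq4J|X^2|$. Likewise, $|XyB|\leq4J|X^2|$. Thus $y^{-1}Xy$ fills $A$ and $B$, and Proposition \ref{productProp} gives $\dim X=1$, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{sec3}

\subsection{Proof of Theorem \ref{angleTheo}}

By Lemmas \ref{powerLem} and \ref{robustLem}, there is $k\leq|\Gamma|^{\delta/2}$ such that $(a^k,b^k)$ is $C$-robust and $L_k$ is $r$-restricted, where $C$ and $r$ depend only on $\delta$. Replacing $a$ and $b$ by their $k$-th powers enlarges their fixed spaces, and so does not decrease $\|P_aP_b\|$. We make this replacement. Let $c$ be as in Lemma \ref{expLem}(3), put $\eta:=\delta/(4c)$, take $m$ from Proposition \ref{flatProp}, and set $\epsilon:=\eta/(4m)$.

The inequality $\|P_aP_b\|>|\Gamma|^{-\epsilon}$ holds in some irreducible constituent $\rho$ of the restriction to $L$, of degree $d$, say. There, $\mu$ acts as the positive operator $P_bP_aP_b$, of norm $\|P_aP_b\|^2$. By Plancherel's formula,
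\[d\,|\Gamma|^{-4m\epsilon}\leq|L|\cdot\|\mu^{\ast m}\|_2^2\leq|\Gamma|^{\eta}.\]
Hence $d\leq|\Gamma|^{2\eta}$, and $\rho(a^j)$ commutes with $\rho(b^j)$ for some $j\leq d^c\leq|\Gamma|^{\delta/2}$. In $\rho$, the nonzero operator $P_{a^j}P_{b^j}$ is then the projection onto the common fixed space of $a^j$ and $b^j$. Since $kj\leq|\Gamma|^{\delta}$, this proves the theorem.\qed

\subsection{Proof of Theorem \ref{cycleTheo} and Corollary \ref{cycleCor}}

Let $\epsilon$ be given by Theorem \ref{angleTheo} for $\delta/4$, and assume that $\|M(\pi,z)\|>|G|^{-\epsilon}$. The group $\Gamma:=G\rtimes\langle\alpha\rangle$ has order at most $|G|^2$. Its elements $a:=x_0^{-1}g_0\alpha x_0$ and $b:=\alpha$ satisfy
\[x_t=x_0a^tb^{-t}.\]
In particular, $T$ divides $|\Gamma|$. Let $\rho$ be the representation of $\Gamma$ induced from $\pi$, and let the group $Z$ of $|\Gamma|$-th roots of unity act on it by scalars. For $\omega\in Z$, consider the elements $a_{\omega}:=(a,z\omega)$ and $b_{\omega}:=(b,\omega)$ of $\Gamma\times Z$. The spectral decompositions of $\rho(a)$ and $\rho(b)$ give
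\[\frac1T\sum_{t=0}^{T-1}z^t\rho(a^tb^{-t})=\sum_{\omega\in Z}P_{a_{\omega}}P_{b_{\omega}}.\]
The left-hand side has norm at least $\|M(\pi,z)\|$. The $P_{a_{\omega}}$ are mutually orthogonal, and so are the $P_{b_{\omega}}$. Hence the right-hand side has norm $\max_{\omega}\|P_{a_{\omega}}P_{b_{\omega}}\|$.

As $|G|\leq|\Gamma\times Z|\leq|G|^4$, Theorem \ref{angleTheo} yields $\omega$, an integer $k\leq|G|^{\delta}$ and a vector $v\neq0$ fixed by $a_{\omega}^k$ and $b_{\omega}^k$. Thus
\[z^{kt}\rho(a^{kt}b^{-kt})v=v\quad\text{for all }t\in\Z.\]
Let $W$ be the space of $\pi$. The space of $\rho$ is the direct sum of the $G$-invariant subspaces $\rho(b^{-u})W$, so the last equation also holds for a nonzero component $\rho(b^{-u})w$ of $v$. Since $b^ua^{kt}b^{-kt}b^{-u}=x_u^{-1}x_{u+kt}$, we obtain $z^{kt}\pi(x_{u+kt})w=\pi(x_u)w$ for all $t$. So $\kappa(\pi,z)\leq|G|^{\delta}$, which proves the theorem.

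For the corollary, let $\pi$ be nontrivial and irreducible. The stabilizer of each nonzero vector is a proper subgroup, so $\kappa(\pi,1)>|G|^{\delta}$ and $\|M(\pi,1)\|\leq|G|^{-\epsilon}$. By Fourier inversion, a product of $m$ random terms of the cycle equals a given element with probability at least $|G|^{-1}(1-(|G|-1)|G|^{-m\epsilon})$. This is positive for $m\geq1/\epsilon$.\qed

\subsection{Proof of Theorem \ref{mixTheo} and Corollary \ref{genCor}}

Let $S^t$ be a nonabelian chief factor of $L$. It is centralized by $L_j$ for some $j\leq(2\mao(S))^{2t}$, so $|S|^t\leq|L:\mathrm{C}_L(S^t)|\leq(2\mao(S))^{2tC}$. By (F1), $L$ is $r$-restricted for some $r=r(C)$.

For (1): Condition (\ref{poly}) passes to quotients, so we may assume that $\rho$ is faithful. Let $\epsilon$ be given by Theorem \ref{angleTheo} for $\delta:=1/(2cC^2)$. If $\|P_aP_b\|>|L|^{-\epsilon}$, then $L_k$ fixes a nonzero vector for some $k\leq|L|^{\delta}$. As $\rho$ is faithful and irreducible, $L_k$ is core-free. Lemma \ref{expLem}(1) gives $\Exp(L)\leq k^{cC}$. Now (\ref{poly}) with $j=\Exp(L)$ gives $|L|\leq k^{cC^2}\leq|L|^{1/2}$, a contradiction.

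For (2): The irreducible $\rho$ with $\Exp(\rho(L))=j$ are trivial on $L_j$, so the squares of their degrees sum to at most $j^C$. By (1), $\|P_aP_b\|\leq j^{-\epsilon}$ in each of them. By Fourier inversion, every value of $(\mu_A\ast\mu_B)^{\ast m}$ differs from $1/|L|$ by at most $|L|^{-1}\sum_{j\geq2}j^{C-m\epsilon}$. For large $m$, this is at most $1/(2|L|)$.

For the converse, the measure in (2) gives mass at least $j^{-2m}$ to $L_j$. So $|L:L_j|\leq\frac32j^{2m}\leq j^{2m+1}$ for $j\geq2$. Finally, Corollary \ref{genCor} follows from (2) and Lemma \ref{robustLem} with $C=\max\{1,2/\delta\}$.\qed

\section{Concluding remarks}\label{sec4}

\subsection{Consequences for pseudorandom number generation}

Consider any family of affine cycles in finite groups $G$, each with a representation $\pi$. By Theorem \ref{cycleTheo} and (\ref{converse}), the family satisfies $\max_z\|M(\pi,z)\|\leq|G|^{-\epsilon}$ for some $\epsilon>0$ if and only if it satisfies $\min_z\kappa(\pi,z)\geq|G|^{\delta}$ for some $\delta>0$. If a power saving in all these sums is taken as the quality criterion, this answers \cite[Question 4.1.2]{Bor1} by an algebraic condition.

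The same condition governs the serial test, because $(x_t,\ldots,x_{t+s-1})$ is an affine cycle in $G^s$. It also controls long segments of the period. If $\|M(\pi,z)\|\leq|G|^{-\epsilon}$ for all $z$, then by completion of sums, the sum of $\pi(x_t)$ over at most $T$ consecutive values of $t$ has norm $O(|G|^{-\epsilon}T\log2T)$.

\subsection{Outlook}

The bound $|G|^{\delta}$ in Theorem \ref{cycleTheo} cannot be replaced by a function of $\|M(\pi,z)\|$ alone. For $G=\Z/(2^s-1)\Z$, the cycle $x_t=2^t$ and the character $x\mapsto e^{2\pi ix/|G|}$, the untwisted mean has absolute value $1-O(1/s)$, whereas $\kappa=s$. We leave two questions open.

\begin{question}
What is the best dependence of $\epsilon$ on $\delta$ in Theorem \ref{angleTheo}?
\end{question}

\begin{question}
Does Theorem \ref{angleTheo} hold for two abelian subgroups of unbounded rank, with subgroups of index at most $|\Gamma|^{\delta}$ in place of $\langle a^k\rangle$ and $\langle b^k\rangle$?
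\end{question}

\end{document}
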